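# Flat closing in convex real projective geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Γ act convex cocompactly on a properly convex domain in real projective space. We prove that if the convex core contains a properly embedded simplex of dimension $k$, or if Γ contains a $k$-dimensional quasi-flat, then Γ contains $\mathbb Z^k$. In particular, Γ is word hyperbolic if and only if it does not contain $\mathbb Z^2$. A divisible convex domain is therefore strictly convex if and only if its dividing group does not contain $\mathbb Z^2$.

## 1. Introduction

Let $\Omega\subset\mathbb P(\mathbb R^d)$ be a properly convex domain with its Hilbert metric, and let $\Gamma\le\operatorname{Aut}(\Omega)$ be an infinite discrete group. The *convex core* $\mathcal C$ is the convex hull in Ω of the accumulation points of all Γ-orbits in Ω. Following Danciger–Guéritaud–Kassel [DGK], Γ is *convex cocompact* if $\mathcal C$ is nonempty and $\Gamma\backslash\mathcal C$ is compact. This includes the case where Γ *divides* Ω, meaning that $\Gamma\backslash\Omega$ is compact.

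The flats of this geometry are the *properly embedded simplices*: open projective simplices $S\subset\Omega$ with $\partial S\subset\partial\Omega$. The group Γ is word hyperbolic exactly when $\mathcal C$ contains no such simplex of dimension at least two ([B1], [DGK, Theorem 1.15]). Call $S$ *periodic* if its stabilizer in Γ acts cocompactly on it.

By the flat torus theorem of Islam–Zimmer [IZ1], abelian subgroups give periodic simplices. The converse question is whether a $k$-dimensional simplex forces a subgroup $\mathbb Z^k$. This is the projective form of Gromov's flat closing problem [G, §6.B₃]. For divisible domains and $k=2$ it is usually attributed to Benoist.

Positive answers were known under additional hypotheses:

* for divisible symmetric domains, by the theory of lattices [PR];
* for divisible domains of dimension three (Benoist [B2]);
* for simplices of codimension one in irreducible divisible domains (Bobb [Bo]);
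* when the maximal simplices are isolated, and in particular when all faces in the ideal boundary have dimension at most one (Islam–Zimmer [IZ2, IZ4]).

In general simplices are not isolated, even in irreducible nonsymmetric divisible domains [BV]. We solve the problem with no additional hypothesis.

**Theorem A.** *Let $\Gamma\le\operatorname{Aut}(\Omega)$ be convex cocompact with convex core $\mathcal C$, and let $k\ge2$. The following are equivalent.*

1. *There is a quasi-isometric embedding $\mathbb R^k\to\Gamma$.*
2. *$\mathcal C$ contains a properly embedded simplex of dimension $k$.*
3. *Γ contains a subgroup isomorphic to $\mathbb Z^k$.*

*When these hold, some properly embedded simplex of the largest dimension occurring in $\mathcal C$ is periodic.*

Combining this with [B1] and [DGK, Theorem 1.15] gives the following.

**Corollary B.** *A convex cocompact group with no $\mathbb Z^2$ subgroup is word hyperbolic and projective Anosov. A closed properly convex projective manifold either is strictly convex or contains a $\pi_1$-injective immersed totally geodesic torus of dimension at least two.*

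Theorem A also shows that the largest rank of a free abelian subgroup is a quasi-isometry invariant among convex cocompact groups.

**Method.** We enlarge a simplex of top dimension to a *fan*, by thickening the edges at one vertex into strictly convex sets. Fans of maximal dimension need not be isolated either. Our main geometric result, Proposition 3.4, is that nearby maximal fans locally have exactly the same set of tangent hyperplanes. An element of Γ that almost preserves a fan therefore acts on a fixed ball of hyperplanes. A topological argument on this ball produces many distinct growth rates for that element. The centralizer theorem of [IZ3] turns these into a periodic simplex.

The rescaling technique goes back to Benzécri [Bz]. The use of maximal families of flats is in the spirit of the flat closing theorem of Bangert–Schroeder for analytic manifolds [BS].

We use three published facts about convex cocompact groups.

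**(I)** [IZ3, Proposition 5.1] An open face of $\partial\Omega$ that meets $\overline{\mathcal C}$ is contained in $\overline{\mathcal C}$. Finite-index subgroups of Γ are convex cocompact with the same core.

**(II)** [IZ3, Theorem 4.1] Let $\gamma\in\Gamma$ have infinite order. There is a subspace $V=V_1\oplus\dots\oplus V_m$, invariant under the centralizer $Z_\Gamma(\gamma)$, such that γ acts on each $V_a$ by a scalar. The set $\Omega\cap\mathbb P(V)$ is nonempty, lies in $\mathcal C$, and has compact quotient by $Z_\Gamma(\gamma)$. It is the relative interior of the convex hull of properly convex domains in the spaces $\mathbb P(V_a)$.

**(III)** [IZ1] A maximal abelian subgroup of Γ is virtually $\mathbb Z^l$ for some $l$, and acts cocompactly on a properly embedded $l$-dimensional simplex in $\mathcal C$.

Sections 2–5 do not use discreteness. Throughout, we pass to subsequences without changing notation.

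## 2. Cones and frames

Write $\mathbb R_+=[0,\infty)$. A *cone* is a closed convex cone $K\ne\{0\}$, containing no line, in a finite-dimensional real vector space. Its interior $K^\circ$, boundary $\partial K$ and dual cone $K^*$ are taken relative to its span. Isomorphisms of cones are linear. We write $x\le y$ when $y-x\in K$.

For $x\in K$, let $F(x)$ be the closed face having $x$ in its relative interior, and put
$$N(x)=\{\beta\in K^*:\beta(x)=0\},\qquad K_x=\{z:\beta(z)\ge0\text{ for all }\beta\in N(x)\}.$$
The tangent cone $K_x$, which may contain lines, has interior $K^\circ+\mathbb Rx$.

A *section* of $K$ is a cone $K\cap E$, where $E$ is a subspace of $\operatorname{span}K$ that meets $K^\circ$. By Hahn–Banach, a functional that is nonnegative on a section extends to an element of $K^*$.

Each $p\in K^\circ$ defines a norm
$$\|z\|_p=\inf\{t\ge0:-tp\le z\le tp\}.$$
The dual norm of $\beta\in K^*$ is $\beta(p)$. If $q\le cp$, then $\|\cdot\|_p\le c\|\cdot\|_q$ and $\|\cdot\|_q^*\le c\|\cdot\|_p^*$.

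For cones of the same dimension, $K_n\to K$ means local Hausdorff convergence. Suppose they span the same space. Then their duals converge, as do the norms at points converging in $K^\circ$. Also $K_n\cap E_n\to K\cap E$ whenever $E_n\to E$ and $E$ meets $K^\circ$.

**Lemma 2.1** (Benzécri). *Let $K_n$ be cones of bounded dimension and $p_n\in K_n^\circ$. After passing to a subsequence and applying linear isomorphisms, $K_n\to K$ and $p_n\to p\in K^\circ$ for some cone $K$.*

*Proof.* By John's ellipsoid theorem, identify the spans with one Euclidean space so that the norms $\|\cdot\|_{p_n}$ are uniformly equivalent to its norm. The cone $K_n$ contains the unit $\|\cdot\|_{p_n}$-ball about $p_n$. Also, $0\le x\le y$ implies $\|x\|_{p_n}\le\|y\|_{p_n}$. Thus a subsequential limit has $\lim p_n$ in its interior and contains no line. ∎

We call this *normalizing at $p_n$*. Two normalizations differ by linear maps that are bounded together with their inverses. Hence they have isomorphic limits along a common subsequence.

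A *class* is a nonempty collection $\mathcal Z$ of cones of bounded dimension that is closed under isomorphisms, sections and limits. Its *rank* is the largest $r$ with $\mathbb R_+^r\in\mathcal Z$. When nonempty, the collection
$$\mathcal Z/m=\{C:C\oplus\mathbb R_+^m\in\mathcal Z\}$$
is a class of rank $r-m$.

**Lemma 2.2.** *Let $K\in\mathcal Z$ and $0\ne x\in\partial K$. Let $Y$ be a subspace of $\operatorname{span}K$ that meets the interior of $K_x$ and satisfies $Y\cap N(x)^\perp=0$. Then $F(x)\oplus(K_x\cap Y)\in\mathcal Z$.*

*Proof.* For $\varepsilon>0$, the cone $\{(u,z)\in\operatorname{span}F(x)\oplus Y:u+\varepsilon z\in K\}$ is isomorphic to a section of $K$. Every limit point as $\varepsilon\to0$ has $u\in F(x)$ and $z\in K_x$. Conversely, if $u\in F(x)^\circ$ and $z\in K^\circ+\mathbb Rx$, then $u+\varepsilon z\in K$ for small ε. So these cones converge to the stated sum. ∎

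**Lemma 2.3.** *If $\mathcal Z$ has rank $r$ and $K\in\mathcal Z$, every chain of nonzero faces of $K$, or of $K^*$, has at most $r$ members.*

*Proof.* Taking $Y$ to be a line in Lemma 2.2 shows that every proper nonzero face of $K$ lies in $\mathcal Z/1$. Every proper nonzero face of $K^*$ lies in some $N(x)$ with $x\ne0$. Taking $Y$ complementary to $N(x)^\perp$ shows that $N(x)\cong(K_x\cap Y)^*$ is dual to a member of $\mathcal Z/1$. Now induct on $r$. ∎

Call a cone of dimension at least two *oval* if all proper nonzero faces of it and of its dual are rays. Projectively, it is a segment or a strictly convex set with $C^1$ boundary. In a class of rank two, every cone other than a ray is oval.

An *$m$-frame* of $K$ is a tuple $(v_1,\dots,v_m)\in K^m$ whose sum lies in $K^\circ$, while the sum of any $m-1$ entries does not. Equivalently, the sum lies in $K^\circ$ and there is a *dual frame* $\alpha_1,\dots,\alpha_m\in K^*$ with $\alpha_i(v_j)=\delta_{ij}$. Thus $m$-frames are the generating tuples of sections isomorphic to $\mathbb R_+^m$. They correspond to properly embedded simplices of dimension $m-1$.

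From now on $\mathcal Z$ has rank $r$, and *frame* means $r$-frame. We call the numbers $\alpha_i(z)$ the *coordinates* of $z$ in the frame, although they need not determine $z$.

**Lemma 2.4.** *Let $(v_i)$ be a frame of $K\in\mathcal Z$, and put $v_I=\sum_{i\in I}v_i$.*

(a) *The dual frame is unique. More precisely, $N(\sum_{j\neq i}v_j)=\mathbb R_+\alpha_i$.*

(b) *$F(v_I)=\{z\in K:\alpha_j(z)=0\text{ for all }j\notin I\}$. This is $\{0\}$ when $I=\varnothing$, and a ray when $|I|=1$.*

(c) *If $|I|=2$, then $F(v_I)$ is oval, and the proper nonzero faces of $N(v_{I^c})$ are rays.*

*Proof.* Along a maximal chain of proper subsets $I$, the faces $N(v_I)$ form a chain with $r$ members. By Lemma 2.3 it cannot be refined. This proves (a) and the second assertion of (c).

Let $\widehat F_I\supset F(v_I)$ be the right side of (b). Both $F(v_I)$ and $\widehat F_I$ increase strictly with $I$. If they differed for some $I$, we could use the first family up to $I$ and the second from $I$ onward. This would give a chain of $r+1$ nonzero faces. The same bound shows that $F(v_i)$ is a ray.

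Finally, if $|I|=2$, descending through $r-2$ proper faces gives $F(v_I)\in\mathcal Z/(r-2)$. Hence $F(v_I)$ is oval. ∎

The entries of a frame and of its dual have norm one at the sum of the frame. So if $K_n\to K$ and the sums of frames of $K_n$ converge in $K^\circ$, the frames and their duals subconverge to a frame of $K$ and its dual.

**Lemma 2.5.** *Let $(v_{i,n})_i$ be frames of $K_n\in\mathcal Z$, with sums $p_n$, and let $w_n\in K_n$. If the coordinates of $w_n$ are bounded, so is $\|w_n\|_{p_n}$. If they tend to $(\delta_{ij})_i$, then $\|w_n-v_{j,n}\|_{p_n}\to0$.*

*Proof.* Along any subsequence, normalize at $p_n$. By Lemma 2.4(b), the sum of the limiting dual frame is positive on $K\setminus\{0\}$. This gives boundedness. By the same lemma, $v_j$ is the only point of $K$ with coordinates $(\delta_{ij})_i$. ∎

## 3. Rigidity of maximal fans

**Definition.** A *fan* in $K\in\mathcal Z$ consists of a ray $\mathbb R_+v\subset K$, the *hub*, and oval cones $G_2,\dots,G_r$, the *blades*, such that:

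* $G_j=K\cap E_j$, where $E_j=\operatorname{span}G_j$, and $v\in\partial G_j$;
* $(v,y_2,\dots,y_r)$ is a frame of $K$ for every choice of $y_j\in\partial G_j\setminus\mathbb R_+v$.

These tuples, with $v$ any generator of the hub, are the *frames of the fan*. We use the same letter $D$ for the fan and for the cone $\mathbb R_+v+\sum G_j$.

Every frame gives a fan with two-dimensional blades. A fan is *maximal* if $\sum\dim E_j$ is as large as possible among all fans in **all** members of $\mathcal Z$. If $r=1$, then $K$ is a ray and this section is trivial.

For example, in the cone of positive semidefinite $r\times r$ matrices, the blocks with indices $\{1,j\}$ are the blades of a fan.

We record three properties.

**(F1) Walls.** Let $(\alpha_j)$ be dual to a frame of $D$. Since $v+y_l\in G_l^\circ$, the functional $\alpha_j$, for $j\ge2$, vanishes on every blade except $G_j$. Up to a positive factor it is therefore independent of the frame. We call $\alpha_2,\dots,\alpha_r$ the *walls*. By Lemma 2.4 they determine the hub and the oval faces
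$$H_j=F(v+y_j)\supset G_j.$$
Once their scales are fixed, put $P_j=\{y\in\partial G_j:\alpha_j(y)=1\}$.

**(F2) $D$ is a section, and each point of $D^\circ$ is the sum of a frame of $D$.** Let $q=\sum w_j\in K^\circ$ with $w_j\in E_j$. Then $\alpha_j(w_j)=\alpha_j(q)>0$. The tangent cone of $G_j$ at $v$ is the half-space $\alpha_j\ge0$. So the line $w_j+\mathbb Rv$ meets $G_j^\circ$, and hence meets $\partial G_j\setminus\mathbb R_+v$ at a point $y_j$. Thus $q=tv+\sum y_j$. Here $t>0$, since it is a coordinate of an interior point. Taking closures shows that $D=K\cap\operatorname{span}D$.

Replacing the other blades by two-dimensional ones, we see also that $G_j\oplus\bigoplus_{l\ne1,j}\mathbb R_+y_l$ is a section.

**(F3) Tangent functionals.** Put
$$X(D)=\{\beta\in K^*:\beta(v)>0\text{ and }\beta\text{ vanishes at a nonzero point of each blade}\}.$$
These are exactly the first dual vectors of frames of $D$. Each $\beta\in X(D)$ kills a unique $y_j\in P_j$, and $H_j\cap\ker\beta=\mathbb R_+y_j$. Since $H_j$ is oval, $\beta|_{H_j}$ depends only on $y_j$ and $\beta(v)$.

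We say that fans converge if their hubs and the spans of their blades converge.

**Lemma 3.1.** *Let $K_n\to K$ in $\mathcal Z$. Let $D_n$ be fans in $K_n$ containing points that converge in $K^\circ$. Then $D_n$ subconverges to a fan $D$ in $K$. The blades and suitably scaled walls converge, and each frame of $D$ is a limit of frames of $D_n$.*

*Proof.* By (F2), we may assume that frames $(v_{l,n})_l$ of $D_n$ converge, together with their duals, and that $E_{j,n}\to E_j$. The sections $G_{j,n}\oplus\bigoplus_{l\ne1,j}\mathbb R_+v_{l,n}$ converge to a section of $K$. The projections to their first summands,
$$z\longmapsto z-\sum_{l\ne1,j}\alpha_{l,n}(z)v_{l,n},$$
also converge. Hence the limiting section is $G_j\oplus\bigoplus_{l\ne1,j}\mathbb R_+v_l$, where $G_j=K\cap E_j=\lim G_{j,n}$ spans $E_j$. In particular $G_j\in\mathcal Z/(r-2)$ is oval. The functional $\alpha_j$ shows that $v_1\in\partial G_j$.

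Any $y_j\in\partial G_j\setminus\mathbb R_+v_1$ is a limit of boundary points of $G_{j,n}$. The sum $v_1+\sum y_j$ lies in $K^\circ$, because $v_1+y_j\in G_j^\circ$ for each $j$. So $(v_1,y_2,\dots,y_r)$ is a limit of frames and has interior sum. It is therefore a frame. ∎

By (F2), the hypothesis of this lemma holds whenever $D_n$ converges to a fan.

**Lemma 3.2.** *Let $D,\widetilde D$ be maximal fans in $K\in\mathcal Z$ with the same walls. If $G_j=\widetilde G_j$ for all $j\ne i$, then $G_i=\widetilde G_i$.*

*Proof.* If $r=2$, then $K$ is oval and maximality gives $G_2=K=\widetilde G_2$. Assume $r\ge3$.

Put $J=\{2,\dots,r\}\setminus\{i\}$. For $y\in P=\prod_{j\in J}P_j$, write $x(y)=\sum_{j\in J}y_j$. Fix $z_0\in P_i$ and put $b=v+z_0$. Since $b+x(y)\in K^\circ$, the map
$$y\longmapsto\{\beta\in N(x(y)):\beta(b)=1\}$$
is upper semicontinuous with nonempty compact values. By Fort's theorem [F], such a map on a Baire space has a point of continuity for the Hausdorff metric. Let $y^0$ be one, and put $x=x(y^0)$. We first prove
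$$\dim N(x)\le\dim E_i.\tag{3.1}$$

Choose a complement $Y$ of $N(x)^\perp$ containing $v$ and $z_0$. This is possible because two dual vectors of the frame formed by $v,z_0,y^0$ show that $v,z_0$ are independent modulo $N(x)^\perp$. Put $G=K_x\cap Y$. Restriction identifies $N(x)$ with $G^*$, and we have $b\in G^\circ$ and $v\in\partial G$. The face $F(x)$ has a section $\mathbb R_+^{r-2}$. So Lemma 2.2 gives $G\in\mathcal Z/(r-2)$, and $G$ is oval. We will construct a fan with a copy of $G$ as its $i$th blade.

Normalize at $p_n=b+nx$, using linear maps $h_n$. Then $h_nK\to K'$ and $h_nD\to D'$, where $D'$ is a fan. For $j\in J$ its walls are
$$\alpha_j'=\lim n^{-1}\alpha_j\circ h_n^{-1}.$$
Each $z\in G^\circ$ satisfies $z+cx\in K$ for some $c>0$. For $w\in Y$, apply this to $z=tb\pm w$ with $t$ large. It follows that $\|w\|_{p_n}$ is bounded. So we may assume $h_n|_Y\to h$. Since $h_nx\to0$, we have $h(G)\subset K'$. The walls $\alpha_j'$, $j\in J$, vanish on $h(Y)$.

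*Claim. For every $y'\in\prod_{j\in J}P_j'$ and every $\lambda\in G^*$, there is $\beta'\in(K')^*$ that kills all the $y_j'$ and satisfies $\beta'\circ h=\lambda$.*

By Lemma 3.1, write $y_j'=\lim h_n(ny_j^n)$ with $y^n\in P$. Then $y_j^n\le c(x+b/n)$ for some constant $c$. Every limit point of $y_j^n$ lies in $P_j\cap F(x)=\{y_j^0\}$, so $y^n\to y^0$.

Write $\lambda=\beta|_Y$ with $\beta\in N(x)$. By the choice of $y^0$, there are $\beta_n\in N(x(y^n))$ with $\beta_n\to\beta$. The functional $\beta_n\circ h_n^{-1}$ is nonnegative on $h_nK$ and takes the bounded value $\beta_n(b)$ at $h_n(b+nx(y^n))$. These points converge to the sum of a frame of $D'$, which is interior to $K'$. So the functionals are bounded, and any limit is a suitable $\beta'$. This proves the claim.

The claim implies that $h$ is injective and that $K'\cap h(Y)=h(G)$. Let $z\in\partial G\setminus\mathbb R_+v$, and let $y'$ be as above. The point $hv+hz+\sum y_j'$ is interior to $K'$, because $v+z\in G^\circ$ dominates a positive multiple of $b$ in $G$. The claim, applied to the dual of the 2-frame $(v,z)$ of $G$, supplies dual vectors for $hv$ and $hz$. The walls $\alpha_j'$ are dual vectors for the $y_j'$. Thus $hv$, $hz$ and the $y_j'$ form a frame.

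Replacing the $i$th blade of $D'$ by $h(G)$ therefore gives a fan in $K'\in\mathcal Z$. Maximality of $D$ proves (3.1).

To finish, recall that $G_i\oplus\bigoplus_{j\in J}\mathbb R_+y_j^0$ is a section. Hence restriction maps $N(x)$ onto $G_i^*$. By (3.1) this is an isomorphism of cones.

Let $\tilde z\in\widetilde P_i$, and let β be the first dual vector of the frame of $\widetilde D$ formed by $v,\tilde z,y^0$. It lies in the proper face $N(x+\tilde z)$ of $N(x)$. So $\beta|_{E_i}\in\partial G_i^*$, and β kills a nonzero point of $G_i\subset H_i$. By (F3) this point is proportional to $\tilde z$. Hence $\widetilde G_i\subset G_i$. Both fans are maximal, so these blades have the same span and are equal. ∎

The next lemma reduces a small change in several blades to a change in one.

**Lemma 3.3.** *Let $K_n\to K$ in $\mathcal Z$. Suppose that $D_n,\widetilde D_n$ are maximal fans in $K_n$ with the same walls, and that both converge to a fan $D$. Then $D_n=\widetilde D_n$ for all large $n$.*

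*Proof.* Otherwise we may assume that $G_{i,n}\ne\widetilde G_{i,n}$ for a fixed $i$, and that corresponding blades have equal dimensions. Choose frames $S_n=(v_n,y_{2,n},\dots,y_{r,n})$ of $D_n$ converging to a frame of $D$. Scale the walls so that $\alpha_{j,n}(y_{j,n})=1$.

Pick $z_n\in P_{i,n}\setminus\widetilde G_{i,n}$. Let $\beta_n$ be the first dual vector of the frame obtained from $S_n$ by replacing $y_{i,n}$ by $z_n$. By (F3), $\beta_n$ is positive on $\widetilde G_{i,n}\setminus\{0\}$. So
$$c_n=\max_{\widetilde G_{i,n}\setminus\{0\}}\frac{\alpha_{i,n}}{\beta_n}$$
is finite and positive. Let $\tilde z_n$ attain it, with $\beta_n(\tilde z_n)=1$.

Let $S_n'$ be $S_n$ with $y_{i,n}$ replaced by $c_nz_n$, and let $q_n$ be its sum. Its first and $i$th dual vectors are $\beta_n$ and $\alpha_{i,n}/c_n$. In this frame $\tilde z_n$ has coordinate 1 in positions $1$ and $i$, and 0 elsewhere.

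*Claim. Let $j\ne1,i$, and let $w_n\in P_{j,n}$ with $\|w_n\|_{q_n}$ bounded. There are $\tilde w_n\in\widetilde G_{j,n}$ with $\|\tilde w_n-w_n\|_{q_n}\to0$.*

By (F3), the coordinates of a point of $H_{j,n}$ in a frame of $D_n$ do not depend on the $i$th entry of that frame. So $w_n$ has bounded coordinates in $S_n$. By Lemma 2.5 it is bounded in the original space, and its limit points lie in $P_j$. Since $G_{j,n}$ and $\widetilde G_{j,n}$ have the same limit, there are $\tilde w_n\in\widetilde G_{j,n}$ with $\tilde w_n-w_n\to0$.

Substitute $w_n$ for the $j$th entry of $S_n$. The resulting dual frames are bounded, so the coordinates of $\tilde w_n$ tend to $(\delta_{lj})_l$. Since $\tilde w_n\in H_{j,n}$, it has the same coordinates in the frame obtained by substituting $w_n$ into $S_n'$. The sum of that frame is at most a bounded multiple of $q_n$. Lemma 2.5 proves the claim.

Now normalize at $q_n$. The fans $D_n$ subconverge to a fan $D'$. By Lemma 2.5, $\tilde z_n$ subconverges to a point of $H_i'$ outside the hub. Take $\tilde y_{j,n}$ from the claim applied to $y_{j,n}$. Then
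$$v_n+\tilde z_n+\sum_{j\ne1,i}\tilde y_{j,n}\in\widetilde D_n$$
converges to an interior point. So $\widetilde D_n$ subconverges to a fan $\widetilde D'$ as well.

The two limits are maximal and have the same walls. For $j\ne i$, the claim gives $G_j'\subset\widetilde G_j'$, and equality follows by dimension. Let $\beta',\alpha_i'$ be the limits of $\beta_n,\alpha_{i,n}/c_n$. We have $\alpha_i'\le\beta'$ on $\widetilde G_i'$, whereas the limit of $c_nz_n$ has $\alpha_i'=1$ and $\beta'=0$. Thus $G_i'\ne\widetilde G_i'$, contradicting Lemma 3.2. ∎

**Proposition 3.4** (Rigidity). *Let $D_n,\widetilde D_n$ be maximal fans in $K\in\mathcal Z$ converging to the same fan $D$, with hub $\mathbb R_+v$. Suppose that $\beta_n\in X(D_n)$ converges to a functional β with $\beta(v)>0$. Then $\beta_n\in X(\widetilde D_n)$ for all large $n$.*

*Proof.* Suppose that $\beta_n\notin X(\widetilde D_n)$ along a subsequence. Choose hub vectors $v_n\to v$ for $D_n$, and scale the walls so that $\alpha_{j,n},\tilde\alpha_{j,n}\to\alpha_j$.

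Let $y_{j,n}\in P_{j,n}$ be killed by $\beta_n$. These points are bounded, since otherwise a limiting direction would be the hub and would be killed by β. So we may assume that the frames $(v_n,y_{2,n},\dots,y_{r,n})$ converge to a frame of $D$. Put
$$x_n=\sum_{j\ge2}y_{j,n},\qquad p_n(t)=v_n+tx_n\quad(t\ge1).$$

For two fans, let $\delta_p$ be the largest Hausdorff distance, in the norm $\|\cdot\|_p$, between unit balls of corresponding subspaces. The subspaces considered are the line of the hub and the spans of the blades. The function $\delta_n(t)=\delta_{p_n(t)}(D_n,\widetilde D_n)$ is continuous, and $\delta_n(1)\to0$.

Fix $0<\varepsilon<1/r$. If $\delta_n(t)\le\varepsilon$, approximate each of $v_n,ty_{2,n},\dots,ty_{r,n}$ in the corresponding subspace of $\widetilde D_n$. By (F2), the sum of the approximations is a point $q\in\widetilde D_n$ with
$$(1-r\varepsilon)p_n(t)\le q\le(1+r\varepsilon)p_n(t).\tag{3.2}$$

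For fixed $n$, this cannot hold for all $t$. Otherwise, dividing by $t$ and letting $t\to\infty$ would give $q\in\widetilde D_n$ lying between two positive multiples of $x_n$. Then $\beta_n(q)=0$. For large $n$, all walls of $\widetilde D_n$ are positive at $x_n$, hence at $q$. So when $q$ is written as a sum of points of the blades, every summand is nonzero and killed by $\beta_n$. Also $\beta_n$ is positive on the hub of $\widetilde D_n$. This gives $\beta_n\in X(\widetilde D_n)$, contrary to assumption.

Thus for large $n$ there is $t_n\ge1$ with $\delta_n(t_n)=\varepsilon$. Normalize at $p_n(t_n)$. By (3.2) and Lemma 3.1, we obtain maximal fans $D^\varepsilon,\widetilde D^\varepsilon$ in a cone $K^\varepsilon\in\mathcal Z$, and an interior point $p^\varepsilon\in D^\varepsilon$, with
$$\delta_{p^\varepsilon}(D^\varepsilon,\widetilde D^\varepsilon)=\varepsilon.$$
These fans have the same walls. Indeed, $\alpha_{j,n}/t_n$ has dual norm one at $p_n(t_n)$, and $p_n(t_n)\le t_np_n(1)$ gives
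$$\bigl\|(\alpha_{j,n}-\tilde\alpha_{j,n})/t_n\bigr\|^*_{p_n(t_n)}\le\|\alpha_{j,n}-\tilde\alpha_{j,n}\|^*_{p_n(1)}\longrightarrow0.$$

Finally let $\varepsilon\to0$ and normalize at $p^\varepsilon$. The distinct fans $D^\varepsilon,\widetilde D^\varepsilon$ subconverge to the same fan, contradicting Lemma 3.3. ∎

## 4. A topological lemma

The following variant of Ważewski's retract argument replaces the stable manifold theorem.

Let $W=W_2\times\dots\times W_s$ be a product of nonzero Euclidean spaces, with norm $|u|=\sum|u_j|$. Write $u_{\le j}$ for the component of $u$ in $W_{\le j}=W_2\times\dots\times W_j$, and similarly for other ranges of indices.

**Lemma 4.1.** *Let σ be a continuous injection from an open neighborhood of $0\in W$ into $W$, with*
$$\sum_j\bigl||\sigma(u)_j|-|u_j|\bigr|\le|u|/10.$$
*Let Λ multiply $W_j$ by $\nu_j>0$, where $\nu_2\le1/10$ and $\nu_{j+1}\le\nu_j/10$. Put $\theta=\Lambda\circ\sigma$. For each $j$ there is $u\ne0$ such that*
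$$0.4\,\nu_j\le\frac{|\theta^{m+1}u|}{|\theta^mu|}\le2.2\,\nu_j\qquad\text{for all }m\ge0.$$

*Proof.* By invariance of domain, choose $\rho>0$ such that σ and $\sigma^{-1}$ are defined and continuous on $\{|u|<\rho\}$. We work in the ball $\{|u|\le\rho/2\}$, which θ maps into itself. Let $A_j$ be its relatively open subset where $|u_{\le j}|>|u|/2$, and put $A_1=\varnothing$.

If $u\in A_j$, then
$$|(\theta u)_{\le j}|>0.4\,\nu_j|u|,\qquad|(\theta u)_{>j}|\le0.06\,\nu_j|u|.$$
So $\theta(A_j)\subset A_j$, and the required lower bound holds on $A_j$. If $\theta u\notin A_{j-1}$, then
$$|\theta u|\le2|(\theta u)_{\ge j}|\le2.2\,\nu_j|u|.$$
It therefore suffices to find a point of $A_j$ whose forward orbit avoids $A_{j-1}$. This is immediate for $j=2$, so let $j\ge3$.

Let $\Sigma\subset A_j$ be the sphere of radius $\rho/2$ in $W_{\le j}$, and put
$$O=\{u:u_{\le j}\ne0\},\qquad O'=\{u:|u|<\rho,\ |u_{\le j}|>|u|/3\}.$$
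Both sets deformation retract onto Σ. The hypothesis on σ gives $\sigma(A_j)\subset O'$ and $\sigma^{-1}(O')\subset O$.

Suppose that $f:\Sigma\to A_j$ is continuous and $\theta f$ is null-homotopic in $O$. Since $\Lambda O=O$, the map $\sigma f$ is null-homotopic in $O$, hence in $O'$. Applying $\sigma^{-1}$ shows that $f$ is null-homotopic in $O$. By induction, no map $\theta^m|_\Sigma$ is null-homotopic in $O$.

If every orbit starting in Σ entered $A_{j-1}$, compactness would give $\theta^m(\Sigma)\subset A_{j-1}$ for some $m$. But $A_{j-1}$ contracts within $O$, along straight lines, to any nonzero point of $W_j$. This is a contradiction. ∎

## 5. Closing

An *exponent* of an automorphism $g$ of a cone $K$ is a number
$$\limsup_{m\to\infty}\beta(g^mx)^{1/m},$$
where $F$ is a nonzero $g$-invariant face, possibly $K$ itself, $x\in F^\circ$, and $0\ne\beta\in F^*$. An exponent of the restriction of $g$ to an invariant face is an exponent of $g$.

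A maximal fan will give one exponent for its hub and one for each blade of dimension at least three. To obtain $r$ exponents, we repeat the construction on the remaining vertices.

### Towers

Fix a maximal fan for $\mathcal Z$. Number its blades so that $G_2,\dots,G_s$ have dimension at least three and the others have dimension two. Here $1\le s\le r$. The fan is then $B\oplus\mathbb R_+^{r-s}$, with $B=\mathbb R_+v+G_2+\dots+G_s$.

The class $\mathcal Z/(r-s)$ has rank $s$. Let $\mathcal B$ consist of those members of this class that are themselves fans with blade dimensions $\dim G_2,\dots,\dim G_s$. We regard the fan structure as part of the data. By Lemma 3.1, $\mathcal B$ is closed under limits. If $B\in\mathcal B$, any section $B\oplus\mathbb R_+^{r-s}$ of a member of $\mathcal Z$ is a maximal fan.

If $s<r$, put
$$\mathcal Z'=\{C:B\oplus C\in\mathcal Z\text{ for some }B\in\mathcal B\}.$$
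This is a class; for closure under limits, apply Lemma 2.1 to the first summands. It contains $\mathbb R_+^{r-s}$, and each $B\in\mathcal B$ has a section $\mathbb R_+^s$. So its rank is $r-s$. Make the same choices for $\mathcal Z'$, and continue.

A *tower* for $\mathcal Z$ is defined recursively. If $s=r$, it is a member of $\mathcal B$. Otherwise it is a cone $B\oplus C\in\mathcal Z$, where $B\in\mathcal B$ and $C$ is a tower for $\mathcal Z'$. Towers exist by induction and the definition of $\mathcal Z'$.

Thus a tower is an ordered direct sum of fans. A *frame of the tower* is a concatenation of frames of its summands. It has $r$ entries, and it remains a frame of the tower when these are multiplied by positive numbers. A *tower in $K$* is a section of $K$ with the structure of a tower. Towers converge if all their hubs and blade spans converge.

**Lemma 5.1.** *Let $T_n$ be towers in $K\in\mathcal Z$, with frames whose sums $p_n$ converge in $K^\circ$. Along a subsequence, $T_n$ converges to a tower in $K$, and the frames converge to one of its frames.*

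*Proof.* The sections $T_n$ subconverge to a section. The projections of $\operatorname{span}T_n$ onto its summands have norm at most one for $\|\cdot\|_{p_n}$. Hence they subconverge, and the limiting section is the direct sum of the limits of the summands. Apply Lemma 3.1 to each summand. The membership conditions in the definition of a tower persist because classes are closed under limits. ∎

**Proposition 5.2.** *Let $K\in\mathcal Z$, let $g_n$ be automorphisms of $K$, and let $T_n$ be towers in $K$. Suppose that $T_n$ and $g_nT_n$ converge to the same tower $T$. Suppose that they have frames $(v_{j,n})_j$ and $(\tilde v_{j,n})_j$ converging to the same frame $(v_j)$ of $T$, with*
$$g_nv_{j,n}=\mu_{j,n}\tilde v_{j,n},\qquad\mu_{j+1,n}/\mu_{j,n}\to0.$$
*Then for all large $n$ and all $1\le j\le r$, the map $g_n$ has an exponent in $[\mu_{j,n}/5,\,5\mu_{j,n}]$.*

*Proof.* We induct on $r$. Let $D_n$ be the maximal fan formed by the first summand of $T_n$ and the vertices $v_{j,n}$, $j>s$. Put $\widetilde D_n=g_nD_n$. Both sequences converge to the corresponding fan $D\subset T$.

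**Step 1: the indices $j>s$.** Assume $s<r$, and put $K'=F(v_{s+1}+\dots+v_r)$. Every element of $X(D)$ vanishes on $K'$. We show that finitely many of them cut out this face.

Let $\beta^1$ be the first dual vector of $(v_j)$. For $2\le j\le s$, replace $v_j$ by a different point of $P_j$, and let $\beta^j$ be the first dual vector of the new frame. The functionals $\beta^1,\beta^j$ are nonproportional elements of $N(\sum_{l\ne1,j}v_l)$. By Lemma 2.4(c), their sum is interior to this face, so it dominates a positive multiple of the wall $\alpha_j$. Lemma 2.4(b) now gives
$$K'=K\cap\ker\beta^1\cap\dots\cap\ker\beta^s.$$

The analogous faces for $D_n$ and $\widetilde D_n$ are cut out in the same way, by functionals that we may take to converge to the $\beta^j$. Apply Proposition 3.4, in both directions, to the pairs $(D_n,D)$ and $(\widetilde D_n,D)$. It shows that all three faces coincide for large $n$. In particular $g_nK'=K'$.

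Let $B$ be the first summand of $T$, and put $z=v_{s+1}+\dots+v_r$. Since $D$ is a section, every element of $B^*$ extends to an element of $N(z)$. So $K_z\cap\operatorname{span}B=B$, and Lemma 2.2 gives $K'\oplus B\in\mathcal Z$. Thus $K'\in\mathcal Z'$.

The remaining summands of $T_n$, $g_nT_n$ and $T$ form towers for $\mathcal Z'$ in $K'$. The induction hypothesis, applied to $g_n|_{K'}$, gives the exponents for $j>s$.

**Step 2: a fixed functional.** We suppress the index $n$, and write $(\alpha_j)$ for the dual of the chosen frame of $D_n$. Put
$$x=v_2+\dots+v_r,\qquad X=\{\beta\in X(D_n):\beta(v_1)=1\}.$$
There is a homeomorphism $\beta\mapsto u$ from $X$ onto a product $W_2\times\dots\times W_s$ of nonzero Euclidean spaces, such that
$$|u_j|=\beta(v_j),\qquad|u|=\beta(x).\tag{5.1}$$

To see this, restrict β to the blades $G_2,\dots,G_s$. This gives a continuous bijection from the closed set $X$ onto
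$$\prod_{j=2}^s\{\lambda\in\partial G_j^*:\lambda(v_1)=1\}.$$
It is proper, since the restrictions determine $\beta(v_1+x)$. So it is a homeomorphism. Let η denote the restriction of λ to $E_j\cap\ker\alpha_1\cap\ker\alpha_j$, and let $W_j$ be the dual of this space, with any Euclidean norm. Since $G_j$ is oval, the $j$th factor is the graph $\lambda(v_j)=f_j(\eta)$ of a finite nonnegative convex function on $W_j$ vanishing only at 0. Put $u_j=f_j(\eta)\eta/|\eta|$, with $u_j=0$ when $\eta=0$. This proves (5.1). When $s=1$, $X$ is a point.

The balls $U=\{\beta\in X:\beta(x)\le1\}$ are bounded uniformly in $n$. By Proposition 3.4, $U\subset X(\widetilde D_n)$ for large $n$. Hence
$$\theta(\beta)=\frac{\beta\circ g}{\beta(gv_1)}$$
defines a continuous injection $U\to X$. With $\nu_j=\mu_j/\mu_1$, we have
$$\theta(\beta)(v_j)=\nu_j\frac{\beta(\tilde v_j)}{\beta(\tilde v_1)}.\tag{5.2}$$
Also $\beta(\tilde v_1)\to1$ uniformly on $U$. So $\sup_{\beta\in U}\theta(\beta)(x)\to0$. For large $n$, Brouwer's theorem gives a fixed point $\hat\beta\in U$, and $\hat\beta(x)\to0$. By Lemma 2.4(a), $\hat\beta$ converges to the first dual vector of the limiting frame.

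For $2\le j\le s$, replace $v_j$ by the point $\hat v_j\in P_j$ killed by $\hat\beta$, and replace $\tilde v_j$ by $g\hat v_j/\mu_j$. The latter is also killed by $\hat\beta$. It lies in $\widetilde P_j$, because $\tilde\alpha_j\circ g=\mu_j\alpha_j$, where $(\tilde\alpha_j)$ is dual to $(\tilde v_j)$. As in the proof of Proposition 3.4, both new vectors are bounded. By (F3), they converge to the $j$th entry of the limiting frame.

All hypotheses are therefore preserved, with the same $\mu_j$. So we may assume $\hat\beta=\alpha_1$, and we use the notation above for the new frames. Now
$$\alpha_1\circ g=\mu_1\alpha_1(\tilde v_1)\,\alpha_1,$$
which gives the exponent for $j=1$.

**Step 3: the indices $2\le j\le s$.** The face $F=K\cap\ker\alpha_1=F(x)$ is $g$-invariant, so it contains $\tilde v_j$. We claim that
$$\sup_{\beta\in U\setminus\{\alpha_1\}}\frac{|\beta(\tilde v_j)-\beta(v_j)|}{\beta(x)}\longrightarrow0.\tag{5.3}$$
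For each $n$, choose any such β and put $t=\beta(x)>0$. In the frame $(tv_1,v_2,\dots,v_r)$, the first coordinate of $\tilde v_j$ is exactly zero, and its $l$th coordinate tends to $\delta_{lj}$ for $l\ge2$. Lemma 2.5 gives $\|\tilde v_j-v_j\|_{tv_1+x}\to0$. Since $\beta(tv_1+x)=2t$, this proves (5.3).

In the coordinates (5.1), let Λ multiply $W_j$ by $\nu_j$. By (5.2) and (5.3), the map $\sigma=\Lambda^{-1}\theta$ satisfies the hypotheses of Lemma 4.1 for large $n$. Let β correspond to the point that lemma provides for the index $j$. Then
$$\frac{\beta(g^{m+1}x)}{\beta(g^mx)}=\mu_1\,(\theta^m\beta)(\tilde v_1)\,\frac{(\theta^{m+1}\beta)(x)}{(\theta^m\beta)(x)}.$$
The middle factor lies in $[1/2,2]$, and the last lies in $[0.4\nu_j,2.2\nu_j]$. So the ratio lies in $[\mu_j/5,5\mu_j]$ for all $m$. Thus $F$, $x$ and $\beta|_F$ give the required exponent. ∎

## 6. Periodic simplices

We prove (2)⇒(3) and the last assertion of Theorem A. By Selberg's lemma and (I), assume that Γ is torsion-free. Lift it to the matrices of determinant $\pm1$ preserving a cone $K_0$ over $\overline\Omega$.

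We first modify the domain away from its core, to control its limits. This is unnecessary when Γ divides Ω. Such smoothings are known (see [CLT, DGK]); we include a short construction.

**Lemma 6.1.** *There is a Γ-invariant convex domain $\Omega'$ with $\mathcal C\subset\Omega'\subset\Omega$ and $\partial\Omega'\cap\partial\Omega\subset\overline{\mathcal C}$, such that Γ acts cocompactly on $\overline{\Omega'}\cap\Omega$, and $\partial\Omega'\cap\Omega$ is smooth with positive definite second fundamental form.*

*Proof.* The closed 1-neighborhood $\mathcal C_1$ of $\mathcal C$ is convex and cocompact. Sequences at bounded Hilbert distance accumulate in the same open face. So (I) gives $\overline{\mathcal C_1}\cap\partial\Omega\subset\overline{\mathcal C}$.

For each point of the frontier of $\mathcal C_1$ in Ω, choose a linear functional ℓ that is positive there and negative on $\overline{\mathcal C}$, signs being taken on $K_0$. The cap $\mathcal C_1\cap\{\ell\ge0\}$ is compact. By cocompactness, there is a family $\mathcal L$ consisting of finitely many Γ-orbits of these functionals, such that at each frontier point some $\ell\in\mathcal L$ is positive. The corresponding caps are locally finite.

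Consider the following power of the characteristic function of $K_0$:
$$\phi(x)=\Bigl(\int_{K_0^*}e^{-\beta(x)}\,d\beta\Bigr)^{-1/d}.$$
It is smooth, Γ-invariant and homogeneous of degree one. Up to a constant, it is the power mean of order $-d$ of the values $\beta(x)$ over a cross-section of $K_0^*$. So it is concave, and its Hessian degenerates only in the radial direction.

Let χ be a smooth convex function that vanishes on $(-\infty,0]$ and is positive elsewhere. On the cone over $\mathcal C_1$, put
$$\Psi=\sum_{\ell\in\mathcal L}\phi\,\chi(\ell/\phi)-\varepsilon\phi.$$
The function $(a,b)\mapsto b\chi(a/b)$ is convex and nonincreasing in $b>0$. Thus each summand is convex, and the Hessian of Ψ is positive definite transversally to rays. The function Ψ is negative on $\mathcal C$. For small $\varepsilon>0$ it is positive on the frontier of $\mathcal C_1$. Take $\Omega'=\{\Psi<0\}$. ∎

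Let $K\subset K_0$ be the cone over $\overline{\Omega'}$. Let $\mathcal Z$ consist of the cones isomorphic to sections of $K$, together with the ellipsoidal cones of dimension at most $d$.

This is a class. To check closure under limits, it suffices to normalize $K$ at an arbitrary sequence of interior points. Modulo Γ, their projective images subconverge to a point of $\overline{\Omega'}\cap\Omega$. If that point is in $\Omega'$, the limit is $K$. Otherwise, work in an affine chart, and let $t_n$ be the distance to the nearest point of $\partial\Omega'$. Rescale about that point by $t_n^{-1}$ in the normal direction and by $t_n^{-1/2}$ in the tangent directions. By Lemma 6.1 the limit is a paraboloid, which is projectively an ellipsoid.

Every properly embedded simplex in $\mathcal C$ gives a section of $K$. Under hypothesis (2), the rank $r$ of $\mathcal Z$ therefore satisfies $r\ge k+1\ge3$, and every such simplex has dimension at most $r-1$.

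**Lemma 6.2.** *If $\gamma\in\Gamma\setminus\{1\}$ has at least $r$ distinct exponents on $K$, then $Z_\Gamma(\gamma)$ acts cocompactly on a properly embedded $(r-1)$-dimensional simplex in $\mathcal C$.*

*Proof.* Take $V=\bigoplus V_a$ from (II), and let γ act on $V_a$ by $\lambda_a>0$. Since $\Omega\cap\mathbb P(V)\subset\mathcal C$, the cone $K\cap V=K_0\cap V$ is a section of $K$. It is a direct sum $\bigoplus_{a=1}^mK_a$ of cones $K_a\subset V_a$.

We show that every nonzero γ-invariant face $F$ of $K$ satisfies $F^\circ\cap V\ne\varnothing$. This is clear for $F=K$. Otherwise let $x\in F^\circ$. If $[x]\in\Omega$, then $F$ is a ray by Lemma 6.1, and γ fixes a point of Ω. This is impossible, so $[x]\in\overline{\mathcal C}$.

Fix $p\in K^\circ\cap V$ and put $q_n=x+p/n$. Then $[q_n]\in\mathcal C$. Since $\gamma x\in F^\circ$, there is $c$ with $c^{-1}q_n\le\gamma q_n\le cq_n$ for all $n$. Choose $\gamma_n\in\Gamma$ with $\gamma_n^{-1}[q_n]$ in a compact subset of $\mathcal C$. By properness, the elements $\gamma_n^{-1}\gamma\gamma_n$ take finitely many values. We may assume they are all equal, so that $z_n=\gamma_n\gamma_1^{-1}$ centralizes γ.

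The points $[q_n]$ stay a bounded Hilbert distance in $\Omega'$ from $[z_np]\in\mathbb P(V)$. So suitable multiples of $z_np$ lie between two fixed positive multiples of $q_n$. A subsequential limit is a point $x'\in F^\circ\cap V$.

Write $x'=\sum x_a$ with $x_a\in K_a$. All $x_a$ lie in the face $F$. For any $x\in F^\circ$ and $0\ne\beta\in F^*$, the sequence $\beta(\gamma^nx)$ is comparable to $\sum_a\lambda_a^n\beta(x_a)$. So every exponent of γ is one of the $\lambda_a$, and $m\ge r$.

Each $K_a$ has a section $\mathbb R_+$, and has a section $\mathbb R_+^2$ unless it is a ray. Since $\mathcal Z$ has rank $r$, it follows that $m=r$ and all $K_a$ are rays. Thus $\Omega\cap\mathbb P(V)$ is the required simplex. ∎

Now choose a tower for $\mathcal Z$. Since $r\ge3$, it is not ellipsoidal, so it can be realized as a tower $T$ in $K$. Let $(w_1,\dots,w_r)$ be one of its frames. Each $[w_j]$ lies on a nontrivial segment of $\partial\Omega'$, and hence lies in $\overline{\mathcal C}$ by Lemma 6.1. So the open simplex spanned by this frame is contained in $\mathcal C$.

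By cocompactness, there are $h_m\in\mathbb R_{>0}\Gamma$ such that the points $h_m\sum_je^{jm}w_j$ lie in a compact subset of $K^\circ$. By Lemma 5.1, there is a sequence $m_n$ along which the towers and frames
$$T_n=h_{m_n}T,\qquad v_{j,n}=e^{jm_n}h_{m_n}w_j$$
converge. We may assume $m_{n+1}-m_n\to\infty$. Put $g_n=h_{m_{n+1}}h_{m_n}^{-1}$. Then
$$g_nT_n=T_{n+1},\qquad g_nv_{j,n}=e^{-j(m_{n+1}-m_n)}v_{j,n+1}.$$

By Proposition 5.2, $g_n$ has at least $r$ distinct exponents for large $n$. So does the element $\gamma\in\Gamma$ of which it is a positive multiple. In particular $\gamma\ne1$, and Lemma 6.2 gives a periodic simplex of dimension $r-1$. This is the largest dimension occurring in $\mathcal C$.

The group $Z_\Gamma(\gamma)$ acts freely, properly and cocompactly on this simplex. It is therefore a cocompact lattice in the automorphism group $\mathbb R^{r-1}\rtimes\mathfrak S_r$ of the simplex. Hence it contains $\mathbb Z^{r-1}$, and so $\mathbb Z^k$. ∎

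## 7. Quasi-flats

The implication (3)⇒(1) follows from (III). Indeed, Γ is quasi-isometric to $\mathcal C$, and a properly embedded simplex is isometric to a normed space.

It remains to prove (1)⇒(2). Suppose that $\mathcal C$ contains no properly embedded $k$-dimensional simplex.

First, there is δ such that every point in the convex hull of $k+1$ points of $\mathcal C$ is within distance δ of the convex hull of some $k$ of them. (Compare the slim simplex theorem of Islam–Rago [IR].) Otherwise there are vectors $w_{0,n},\dots,w_{k,n}$ in the cone over $\mathcal C$, with sum $q_n$, such that $[q_n]$ is at distance at least $n$ from every $[q_n-w_{i,n}]$. Using $\mathbb R_{>0}\Gamma$, assume that $q_n$ converges in $K_0^\circ$ and that $w_{i,n}\to w_i$. No sum of $k$ of the $w_i$ is interior. So they form a $(k+1)$-frame of $K_0$ spanning a properly embedded simplex in $\mathcal C$, a contradiction.

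Second, the convex hull of $k$ points of $\mathcal C$ with pairwise distances at most $R\ge1$ is covered by $O(R^{k-1})$ balls of uniformly bounded radius. To see this, choose lifts with $p_i\le e^{2R}p_j$ for all $i,j$, in the order defined by $K_0$. Write a point of the hull as $q=\sum a_ip_i$ with $\max a_i=1$. Round each $a_i$ up to a number $e^{-l}$, with $l\in\{0,\dots,\lceil2R\rceil\}$. The resulting vector $q'$ satisfies $q\le q'\le(e+k)q$. There are $O(R^{k-1})$ possibilities for $q'$, since one coefficient equals 1.

Combining the two statements, the same covering bound holds for the convex hull of $k+1$ points.

Now suppose that $f:\mathbb R^k\to\mathcal C$ is a quasi-isometric embedding. It is bi-Lipschitz on a sufficiently sparse net. Extending its inverse coordinatewise by McShane's theorem gives a Lipschitz map $\pi:\mathcal C\to\mathbb R^k$, with $\pi f$ at bounded distance from the identity.

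Dilate a fixed periodic triangulation of $\mathbb R^k$ by a large factor $L$. Let $f_L:\mathbb R^k\to\mathcal C$ agree with $f$ on the vertices and be affine on each simplex, in an affine chart containing $\overline\Omega$. Hilbert balls are convex, so the image of each simplex has diameter $O(L)$. The continuous map $\pi f_L$ is therefore within $O(L)$ of the identity, and hence is surjective.

It follows that the images of $O(1)$ simplices cover a Euclidean ball of radius $L$. By the covering bound, each image has Lebesgue measure $O(L^{k-1})$. This is impossible for large $L$, which completes the proof of Theorem A. ∎
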